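\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\id}{{\rm id}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ke}{\mathcal{E}}
\newcommand{\kf}{\mathcal{F}}
\newcommand{\kl}{\mathcal{L}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\kq}{\mathcal{Q}}
\newcommand{\ks}{\mathcal{S}}
\newcommand{\kx}{\mathcal{X}}
\newcommand{\ky}{\mathcal{Y}}
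\newcommand{\kz}{\mathcal{Z}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\llv}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Sn}{\mathfrak{S}}
\newcommand{\congpf}{\xrightarrow{\ \sim\ }}
\renewcommand{\cong}{\simeq}

\begin{document}

\title[]{Canonical isomorphisms between motives of derived equivalent K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We show that the isomorphism between the transcendental Chow motives of two K3 surfaces induced by a derived equivalence depends only on its action on transcendental cohomology. In particular, Bloch's conjecture holds for all symplectic autoequivalences of complex projective K3 surfaces.
\end{abstract}

\maketitle

K3 surfaces $S$ and $S'$ with equivalent derived categories have isomorphic Chow motives. This is a theorem of Huybrechts \cite{HuyMot}. It was extended to twisted K3 surfaces in \cite{HuyIso}, and Fu and Vial \cite{FV} showed that the isomorphism can be chosen to respect the Frobenius algebra structures. Its content lies in the transcendental parts: for every equivalence $\Phi\colon\Db(S)\congpf\Db(S')$, the codimension two part of the Mukai vector of the kernel defines an isomorphism
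$$t(\Phi)\colon\hh^2_\tr(S)\congpf\hh^2_\tr(S').$$
However, there are infinitely many equivalences to choose from, and one would like to know how many isomorphisms they produce. The Bloch--Beilinson conjectures predict that $t(\Phi)$ is determined by its action on cohomology. For a very general complex projective K3 surface, it would then be unique up to sign.

An equivalent formulation is that an autoequivalence acting trivially on the transcendental cohomology acts trivially on zero-cycles of degree zero. This form of Bloch's conjecture goes back to Huybrechts \cite{HuyMSRI}, who proved it for autoequivalences acting trivially on the \emph{entire} cohomology \cite{HuyJEMS}. Over $\CC$, it was established for automorphisms of finite order in \cite{Voisin,HuyAut}, for Picard number $\rho(S)\geq3$ by Li, Yu and Zhang \cite{LYZ}, and for $\rho(S)=2$ with anisotropic N\'eron--Severi lattice by Chen and Li \cite{CL}, who also settle the case of arbitrary automorphisms. The last two articles write an isometry of the Mukai lattice as a product of reflective involutions and unipotent elements. For $\rho(S)=1$, and for $\rho(S)=2$ with isotropic N\'eron--Severi lattice, the fundamental groups of modular curves obstruct such factorizations, and only special cases are known, cf.\ \cite{CL}.

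\medskip

In this note we prove the conjecture for all Picard numbers. We write $H^2_\tr(S)$ for the orthogonal complement of $\NS(S)$ in de Rham cohomology or, in positive characteristic, in rational crystalline cohomology.

\begin{thm}\label{thm:main}
Let $S$ and $S'$ be K3 surfaces over an algebraically closed field $k$ of characteristic $\neq2$, and let $\Phi_1,\Phi_2\colon\Db(S)\congpf\Db(S')$ be exact $k$-linear equivalences. Then the isomorphisms of Chow motives
$$t(\Phi_1),\,t(\Phi_2)\colon\hh^2_\tr(S)\congpf\hh^2_\tr(S')$$
coincide if and only if $\Phi_1$ and $\Phi_2$ induce the same map $H^2_\tr(S)\congpf H^2_\tr(S')$.
\end{thm}

Over $\CC$, this turns the existence statements of \cite{HuyMot,FV} into a functor. Call a Hodge isometry $\varphi\colon H^2(S,\QQ)\congpf H^2(S',\QQ)$ \emph{admissible} if it identifies the integral transcendental lattices $T(S)$ and $T(S')$. By the theorems of Mukai, Orlov and Witt, there is one if and only if $\Db(S)\cong\Db(S')$.

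\begin{cor}\label{cor:functor}
Every admissible isometry $\varphi$ between complex projective K3 surfaces lifts to an isomorphism of Frobenius algebra objects
$$\hh(\varphi)\colon\hh(S)\congpf\hh(S'),$$
in such a way that $\hh(\varphi'\circ\varphi)=\hh(\varphi')\circ\hh(\varphi)$ and that the transcendental part of $\hh(\varphi)$ is $t(\Phi)$ for \emph{every} equivalence $\Phi$ that agrees with $\varphi$ on $T(S)$.
\end{cor}

The idea is to replace $S$ by a suitable Hilbert scheme $S^{[n]}$. For $\rho(S)=1$, the additional divisor class enlarges the modular group to a Hilbert modular group, where the missing factorization into unipotent elements does exist. To use it, we need to know that relations between autoequivalences of $S^{[n]}$ lift from cohomology to Chow groups. This is our second result, a higher-dimensional version of the theorem of \cite{HuyJEMS} quoted above.

\begin{thm}\label{thm:HK}
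Let $X$ be a complex projective hyperk\"ahler manifold of ${\rm K3}^{[n]}$-type, $n\geq2$, and let $E\in\Db(X\times X)$ be the kernel of an autoequivalence whose action on $H^*(X,\QQ)$ commutes with the Looijenga--Lunts--Verbitsky algebra. Then
$$v(E)=\pm[\Delta_X]\ \text{ in }\ \CH^*(X\times X)\otimes\QQ.$$
\end{thm}

Finite-dimensionality of motives is not used anywhere.

\section{From cohomology to Chow groups}\label{sec:HK}

From now on, Chow groups and Grothendieck groups have rational coefficients. The Mukai vector $v(E)=\ch(E)\sqrt{{\rm td}(X\times X)}$ of the kernel of $\Psi=\Phi_E$ is also denoted $v(\Psi)$, and $\Psi^H$ is its action on cohomology.

This section proves Theorem \ref{thm:HK}. As for K3 surfaces in \cite{HMS,HuyJEMS}, we deform the kernel in a non-algebraic direction. We deform a gerbe of high order along with it, which removes the need for stability conditions on the generic fibre.

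\subsection{} Let $\widetilde H(X)\coloneqq\QQ\alpha\oplus H^2(X,\QQ)\oplus\QQ\beta$ be the orthogonal sum of the Beauville--Bogomolov form and a hyperbolic plane, with $\alpha^2=\beta^2=0$ and $(\alpha,\beta)=-1$. The Looijenga--Lunts--Verbitsky algebra $\llv\subset{\rm End}(H^*(X,\QQ))$ is isomorphic to $\so(\widetilde H(X))$, see \cite{LL}. It contains the grading operator, the cup products with classes in $H^2(X,\QQ)$, and $\so(H^2(X,\QQ))$, which acts by derivations.

We call a cohomology class on $X$ or $X\times X$ \emph{invariant} if it is annihilated by $\so(H^2(X,\QQ))$. A rational class is invariant if and only if it is a Hodge class on a very general small deformation $X_t$, respectively $X_t\times X_t$, and it is then a Hodge class for all $t$. The Todd class is invariant, and no non-zero class of degree two is.

\begin{lem}[Verbitsky]\label{lem:tri}
Let $Z$ be an effective cycle of pure dimension on $X$ or $X\times X$ with invariant class. Then the image of any component of $Z$ in any factor $X$ is a point or all of $X$.
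\end{lem}

\begin{proof}
For each hyperk\"ahler metric on $X$, the associated $\mathfrak{su}(2)$ lies in $\so(H^2(X,\RR))$ and so annihilates $[Z]$. By Wirtinger's inequality all components of $Z$ are trianalytic \cite{Ver1}, and so are their images in $X$. As this holds for every metric, the images are absolutely trianalytic. A manifold of ${\rm K3}^{[n]}$-type has no proper absolutely trianalytic subvariety of positive dimension \cite{Ver2}, cf.\ \cite{SV}.
\end{proof}

\subsection{} A perfect complex $Q$ on a smooth projective variety $Y$ is \emph{semiregular} if the map
$$\sigma\colon\Ext^2(Q,Q)\longrightarrow\bigoplus_q H^{q+2}(Y,\Omega^q_Y),\qquad \xi\longmapsto{\rm Tr}(\xi\circ\exp(-{\rm at}(Q))),$$
of Buchweitz and Flenner \cite{BF1} is injective. This property is unaffected by tensoring with a line bundle, and the definition also makes sense on a $\mu_\ell$-gerbe over $Y$.

Let $\ky$ be a smooth formal deformation of $Y$ over $\CC[[t]]$, or a $\mu_\ell$-gerbe over one. We say that $\ch(Q)$ \emph{stays Hodge} if the horizontal extension of each $\ch_p(Q)$ lies in the $p$-th step of the Hodge filtration. This is necessary for $Q$ to extend to a perfect complex on $\ky$. We use Pridham's converse \cite[Cor.\ 2.25, Rem.\ 2.26]{Pridham}, applied order by order.

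\begin{thm}[Pridham]\label{thm:semireg}
If $Q$ is semiregular and $\ch(Q)$ stays Hodge, then $Q$ extends to a perfect complex on $\ky$.\qed
\end{thm}

\begin{lem}\label{lem:semireg}
The kernel $E$ of any autoequivalence of $\Db(X)$ is semiregular.
\end{lem}

\begin{proof}
As $\Phi_E$ is an equivalence, the Hochschild cohomology of the second factor maps isomorphically to $\Ext^*(E,E)$. Under the Hochschild--Kostant--Rosenberg isomorphism, the composition
$$\bigoplus_{p+q=2}H^q(X,{\textstyle\bigwedge^p}T_X)\cong HH^2(X)\congpf\Ext^2(E,E)\xrightarrow{\ \sigma\ }H^*(X\times X,\CC)$$
sends $\gamma$ to the contraction $\gamma\lrcorner\,\ch(E)$ in the second factor, up to signs on the graded pieces \cite[Cor.\ 6.3.2]{BF2}. The correspondence $\ch(E)$ acts bijectively on $H^*(X,\CC)$. Hence $\gamma\lrcorner\,\ch(E)=0$ implies that contraction with $\gamma$ vanishes on $H^*(X,\CC)$. Applied to a holomorphic volume form, this gives $\gamma=0$.
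\end{proof}

\subsection{} Let now $\Psi=\Phi_E$ be as in Theorem \ref{thm:HK}. Then $\Psi^H$ preserves degrees and commutes with multiplication by $H^2(X,\QQ)$. So it acts by a scalar on the subalgebra generated by $H^2(X,\QQ)$, and this scalar is $\pm1$ because $\Psi^H$ preserves the Mukai pairing. Moreover, the cohomology class $\ch(E)$ is invariant.

Choose a disc through the origin of the Kuranishi space of $X$ that contains a very general point, and let $\kx$ be the induced formal deformation over $\CC[[t]]$. A rational class on $X$ that stays Hodge on $\kx$ is invariant. This remains true after a base change to $\CC[[t^{1/e}]]$. Products of $\kx$ are taken over $\CC[[t]]$, and the subscripts $0$ and $\eta$ denote special fibres and rigid analytic generic fibres.

Represent $E$ by a bounded complex of vector bundles and fix an integer $\ell$ greater than the sum of their ranks. Let $H$ be a line bundle on $X$ with primitive class $h$. The $\mu_\ell$-gerbe of $\ell$-th roots of $H$ extends uniquely to $\kx$, although $H$ does not. A \emph{twisted} sheaf on $\kx$ is a sheaf of weight one on this gerbe, and on $\kx\times\kx$ we use the weights $(-1,1)$. On $X$ itself, twisted sheaves are of the form $F\otimes H^{1/\ell}$ and have Chern character $\ch(F)\exp(h/\ell)$.

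Consider the twisted complex
$$E'\coloneqq E\otimes(H^{-1/\ell}\boxtimes H^{1/\ell}).$$
Since $\Psi^H$ commutes with multiplication by $h$, one has $\ch(E')=\ch(E)$ in cohomology. By Lemma \ref{lem:semireg} and Theorem \ref{thm:semireg}, $E'$ extends to a twisted perfect complex $\ke$ on $\kx\times\kx$.

For a twisted perfect complex $\kq$ on $\kx$ or $\kx\times\kx$, let $\kf^i(\kq)$ be its $i$-th cohomology sheaf modulo $t$-power torsion. It is coherent and flat over $\CC[[t]]$. The derived restriction of a $t$-power torsion sheaf to the special fibre has trivial class, so
\begin{equation}\label{eqn:K}
[\kq_0]=\sum(-1)^i[\kf^i(\kq)_0]
\end{equation}
in the Grothendieck group of twisted sheaves on the special fibre.

\begin{lem}\label{lem:graph}
Up to shift, $\ke_\eta$ is a twisted line bundle on the graph of a morphism $\kx_\eta\to\kx_\eta$.
\end{lem}

\begin{proof}
After a base change to some $\CC[[t^{1/e}]]$, any given classical point of $\kx_\eta$ comes from a section $x$ of $\kx$. Let $\kq$ be the restriction of $\ke$ to $x\times\kx$, so that $\kq_0\cong\Psi(k(x_0))\otimes H^{1/\ell}$. Locally, $\kq$ is a complex of free modules of total rank less than $\ell$. So if we write $\kf^i(\kq)_0=F\otimes H^{1/\ell}$, the rank $r$ of $F$ is less than $\ell$.

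The class $\ch(F)\exp(h/\ell)$ stays Hodge and is therefore invariant. In degree two this says ${\rm c}_1(F)+rh/\ell=0$. As $h$ is primitive, $\ell$ divides $r$, and hence $r=0$. If $F\neq0$, the leading term of the invariant class is the class of an effective cycle of positive codimension, so $F$ has finite support by Lemma \ref{lem:tri}. Thus $\kq_\eta$ has finite support. It is non-zero by (\ref{eqn:K}).

By semicontinuity, $\kq_\eta$ has no self-extensions of negative degree and only scalar endomorphisms. In particular, it is supported at a single point. A non-zero map from its highest to its lowest cohomology sheaf induces a non-zero self-extension, so $\kq_\eta$ is a shifted sheaf. A sheaf of finite length with only scalar endomorphisms is the skyscraper sheaf of a rational point.

This applies to all classical points of the connected space $\kx_\eta$. Hence a shift of $\ke_\eta$ is a sheaf, flat over the first factor, with one-dimensional fibres. It is therefore invertible on its support, and the support is finite and flat of degree one over the first factor.
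\end{proof}

\subsection{} We can now specialize back to $X\times X$.

\begin{proof}[Proof of Theorem \ref{thm:HK}]
By Lemma \ref{lem:graph}, exactly one of the sheaves $\kf^i(\ke)$ is non-zero. Call it $\kf$ and let $\kz\subset\kx\times\kx$ be its schematic support. Then $\kz$ is flat over $\CC[[t]]$, of relative dimension $2n$, and $[E']=\pm[\kf_0]$ by (\ref{eqn:K}). So the support cycle $Z$ of $\kf_0$ is effective with invariant class $\pm\ch_{2n}(E)$. It acts on $H^0$, $H^2$ and $H^{4n}$ by a common sign, which is $+1$ by effectivity. In particular, $Z$ has degree one over both factors.

By Lemma \ref{lem:tri}, a component of $Z$ either is a fibre of one of the projections or dominates both factors. Fibres act as zero on $H^2$, so there is a component of the second kind, and the degrees leave no room for anything else. Thus $Z$ is the graph of a birational map acting trivially on $H^2(X,\QQ)$. This map fixes an ample class and so is an automorphism. It is the identity, since $\Aut(X)$ acts faithfully on $H^2(X,\QQ)$, see \cite{Beau,HT}.

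It follows that $\kz$ is finite over the first factor. The finite $\ko_\kx$-algebra $\ko_\kz$ has no $t$-torsion and agrees with $\ko_\kx$ after inverting $t$, so it equals $\ko_\kx$ by normality. Hence $\kz$ is the graph of an automorphism of $\kx$ lifting the identity. As $H^0(X,T_X)=0$, it is the diagonal.

On the diagonal the twists cancel. So $\kf$ is a coherent sheaf on the regular formal scheme $\kx$, invertible on $\kx_\eta$. Its reflexive hull $\kl$ is a line bundle, and $\kl/\kf$ is $t$-power torsion. Therefore $[\kf_0]=[\Delta_*\kl_0]$. Finally, ${\rm c}_1(\kl_0)$ is invariant, so $\kl_0$ is trivial. This shows $[E]=\pm[\ko_\Delta]$, and hence $v(E)=\pm[\Delta_X]$.
\end{proof}

\section{From unipotent elements to spin groups}\label{sec:groups}

For a non-degenerate even lattice $M$ we put $q(x)\coloneqq(x,x)/2$ and $\widetilde M\coloneqq\ZZ\alpha\oplus M\oplus\ZZ\beta$, so that $(r,y,s)^2=(y,y)-2rs$. Let $\tau(r,y,s)\coloneqq(-s,y,-r)$. For $x\in M$, the Eichler transvections $B_x$ and $B'_x\coloneqq\tau B_x\tau$ are given by
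\begin{align*}
B_x(r,y,s)&=(r,\ y+rx,\ s+(x,y)+r\,q(x)),\\
B'_x(r,y,s)&=(r-(x,y)+s\,q(x),\ y-sx,\ s).
\end{align*}
They act trivially on the discriminant group $\widetilde M^*/\widetilde M$. Their logarithms $b_x$ and $b'_x$ depend linearly on $x$ and generate $\so(\widetilde M_\QQ)$. We use the same letters for the unipotent lifts to $\Spin(\widetilde M_\QQ)$ and denote by $E(M)$ the group generated by these lifts. The same notation is used over $\ZZ_p$.

Throughout this section, $N$ is an even lattice of signature $(1,\rho-1)$. We fix $h\in N$ with $q(h)>0$ and a prime $m$ not dividing $q(h)$,\footnote{In the application, $N=\NS(S)$ and $L=\NS(S^{[m+1]})$.} and we set
$$L\coloneqq N\oplus\ZZ\delta,\qquad q(\delta)=-m.$$
This choice has two consequences. For every prime $p$, one of $q(h)$ and $q(\delta)$ is a $p$-adic unit. Moreover, $-q(h)q(\delta)$ is positive and not a square.

\subsection{} The group $G\coloneqq\Spin(\widetilde L_\QQ)$ is simply connected, isotropic over $\QQ$ and of real rank two. For $\rho\geq2$ it is absolutely almost simple. For $\rho=1$ it is the Weil restriction of $\SL_2$ over the real quadratic field $\QQ(\sqrt{m\,q(h)})$. Two classical theorems apply to such a group.
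\begin{enumerate}
\item[(i)] Arithmetic subgroups of the unipotent radicals of two opposite proper parabolic $\QQ$-subgroups, contained in a common arithmetic subgroup of $G$, generate a subgroup of finite index in it \cite{Vas,Ven}.\footnote{This is often stated for minimal parabolic subgroups. The stabilizers of $\QQ\alpha$ and $\QQ\beta$ are minimal unless $L$ contains an isotropic vector $w\neq0$. In that case, for $x\perp w$, the commutator of $B'_w$ and $B_x$ is an Eichler transvection of $L$ along $w$, up to a factor $B_{\pm q(x)w}$. These commutators provide the missing root groups.}
\item[(ii)] Every arithmetic subgroup of $G(\QQ)$ is a congruence subgroup \cite{Serre,Rag,PR}. Here one uses that the ground field, $\QQ$ or real quadratic, is not totally imaginary.
\end{enumerate}
In particular, $E(L)$ is a congruence subgroup. In other words, it is the intersection of $G(\QQ)$ with its closure in $G(\mathbb A_f)$. A passage from local to global generation is also at the heart of \cite{LYZ,CL}. The role of $\delta$ is to make it available for every $N$.

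\begin{prop}\label{prop:gen}
Let $g\in\SO(\widetilde N)$ act trivially on the discriminant group and preserve the orientation of positive planes. Then $g$ lifts to an element $\tilde g\in\Spin(\widetilde N_\QQ)(\QQ)$, and $\tilde g\in E(L)$.
\end{prop}

\begin{proof}
Fix a prime $p$. We first show, following Eichler's method, that after multiplication by an element of $E(N_p)$ the isometry $g$ fixes $N_p$ pointwise.

Let $x_1,\ldots,x_\rho$ be a basis of $N_p^*$ and assume that $g$ fixes $x_1,\ldots,x_{i-1}$. Let $N'\subset N_p$ be their orthogonal complement, which is dual to $N_p^*/\langle x_1,\ldots,x_{i-1}\rangle$. The transvections $B_w$ and $B'_w$ with $w\in N'$ fix $x_1,\ldots,x_{i-1}$, and we use them to move $g(x_i)=(r,y,s)$ back to $x_i$. Note that $r,s\in\ZZ_p$ and $y-x_i\in N'$.

If neither $r$ nor $s$ is a unit, then $y$ is primitive in $N_p^*/\langle x_1,\ldots,x_{i-1}\rangle$. So $(w,y)$ is a unit for some $w\in N'$, and applying $B'_w$ makes $r$ a unit. By the symmetry $\tau$, we may therefore assume that $r$ is a unit. Then $B_{(x_i-y)/r}$ sends $(r,y,s)$ to a vector $(r,x_i,s')$, and comparing squares gives $s'=0$. Finally, $B'_w$ with $(w,x_i)=r$ sends $(r,x_i,0)$ to $x_i$.

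Thus, over $\ZZ_p$, the isometry $g$ is the product of transvections and an isometry
$$d_a\colon(r,y,s)\longmapsto(ar,y,a^{-1}s),\qquad a\in\ZZ_p^*,$$
whose spinor norm is $a$. So the spinor norm of $g$ has even valuation at every prime. It is also positive, because $g$ lies in the identity component of $\SO(2,\rho)$. Hence it is trivial, $g$ has a lift $\tilde g$, and $a$ is a square in $\ZZ_p^*$.

Choose $u\in\{h,\delta\}$ with $q(u)\in\ZZ_p^*$. The spin group of $\langle\alpha,u,\beta\rangle$ is $\SL_2$, and the transvections $B_{cu}$ and $B'_{cu}$ with $c\in\ZZ_p$ are the elementary matrices. They generate $\SL_2(\ZZ_p)$, which contains both lifts of $d_a$. Therefore $\tilde g\in E(L_p)$ for all $p$.

Since $L$ is dense in $\prod L_p$, the closure of $E(L)$ in $G(\mathbb A_f)$ contains each $E(L_p)$, and hence their product. So it contains $\tilde g$. As $E(L)$ is a congruence subgroup, $\tilde g\in E(L)$.
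\end{proof}

\subsection{} The next statement is a superrigidity result in the spirit of \cite{Serre}. The algebra to which we apply it has infinite dimension, so we give a direct proof.

\begin{prop}\label{prop:rigid}
Let $R$ be a $\QQ$-algebra and let $x\mapsto e_x$ and $x\mapsto f_x$ be linear maps $L_\QQ\to R$, each with image consisting of pairwise commuting nilpotent elements. Assume that every word in the $B_x$ and $B'_x$, $x\in L$, that is trivial in $\SO(\widetilde L)$ becomes $\pm1$ when $B_x$ is replaced by $\exp(e_x)$ and $B'_x$ by $\exp(f_x)$.

Then the $e_x$ and $f_x$ generate a finite-dimensional subalgebra $R_0\subset R$, and there is a homomorphism of algebraic groups $\pi\colon G\to R_0^*$ with $\pi(B_x)=\exp(e_x)$ and $\pi(B'_x)=\exp(f_x)$.
\end{prop}

\begin{proof}
Define $\{x,y,z\}\in L_\QQ$ by $[[b_x,b'_y],b_z]=b_{\{x,y,z\}}$ and put
$$D(x,y,z)\coloneqq[[e_x,f_y],e_z]-e_{\{x,y,z\}}.$$
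This is trilinear and, by the Jacobi identity, symmetric in $x$ and $z$. We claim that $D=0$.

Suppose first that $x\in L$ and $y\in L_\QQ$ are orthogonal and that $-q(x)q(y)$ is positive and not a square. Let $F$ be the real quadratic field generated by its square root. The spin group of $\langle\alpha,x,y,\beta\rangle$ is $\SL_2(F)$, in such a way that the transvections $B_w$ and $B'_w$, $w\in\langle x,y\rangle$, are the upper and lower elementary matrices $u(\cdot)$ and $u'(\cdot)$. Write $B_x=u(a)$ and $B'_y=u'(b)$. The Killing form pairs $b_x$ and $b'_y$ to a non-zero multiple of $(x,y)$, and also to a non-zero multiple of ${\rm Tr}_{F/\QQ}(ab)$. So $ab$ has trace zero, i.e.\ it is a tangent vector to the norm one torus of $F$.

For $\varepsilon\in F^*$ and $c\coloneqq(\varepsilon-1)/a$ one has
\begin{equation}\label{eqn:word}
d(\varepsilon)\coloneqq{\rm diag}(\varepsilon,\varepsilon^{-1})=u'(-c/\varepsilon)\,u(a)\,u'(c)\,u(-a/\varepsilon).
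\end{equation}
Let $P(\varepsilon)\in R$ be the corresponding product of four exponentials. If $\varepsilon$ has norm one, then $d(\varepsilon)$ fixes $\alpha$ and $\beta$ and conjugates $B_z$ to $B_{d(\varepsilon)z}$. If, in addition, $\varepsilon$ is a unit congruent to $1$ modulo a sufficiently divisible integer, all four factors in (\ref{eqn:word}) are transvections by vectors of $L$. The assumption then gives
$$P(\varepsilon)\exp(e_z)P(\varepsilon)^{-1}=\pm\exp(e_{d(\varepsilon)z})\qquad\text{for } z\in L.$$
The sign is $+$ by unipotence, and so
\begin{equation}\label{eqn:conj}
P(\varepsilon)\,e_z=e_{d(\varepsilon)z}\,P(\varepsilon).
\end{equation}
Both sides are regular functions on the norm one torus, with values in a finite-dimensional subspace of $R$. There are infinitely many units as above, so (\ref{eqn:conj}) holds on the whole torus. Differentiating at $\varepsilon=1$ in the direction $ab$, and using that the $e_w$ commute, we find
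$$\sum_{j\geq1}\frac1{j!}\,[{\rm ad}(e_x)^j(f_y),e_z]=e_{\{x,y,z\}}.$$
Replace $(x,y)$ by $(\lambda x,y/\lambda)$ with $\lambda\in\ZZ_{>0}$. The constant term in $\lambda$ is the identity $D(x,y,z)=0$.

The pair $(h,\delta)$ is of the kind just considered, and so are its images under rational isometries and rescalings of either vector. These are Zariski dense in the irreducible quadric $\{(x,y)=0\}\subset L_\QQ\times L_\QQ$. Hence $D(x,y,z)=(x,y)\,\phi(z)$ for a linear map $\phi$. Given $z\neq0$, we can find $x$ and $y$ with $(x,y)=1$ and $(z,y)=0$, as $L$ has rank at least two. Symmetry in $x$ and $z$ then gives $\phi(z)=0$. Thus $D=0$, and the same argument applies with the roles of $e$ and $f$ exchanged.

It follows that the Lie subalgebra $\mathfrak a\subset\so(\widetilde L_\QQ)\oplus R$ generated by the pairs $(b_x,e_x)$ and $(b'_y,f_y)$ is spanned by these pairs and their brackets, and that it is perfect. An element in the kernel of $\mathfrak a\to\so(\widetilde L_\QQ)$ is a combination of the brackets and, by the identities just proved, commutes with all generators. So $\mathfrak a$ is a perfect central extension of a semisimple Lie algebra, and the kernel vanishes. We obtain a Lie algebra homomorphism $\so(\widetilde L_\QQ)\to R$ with $b_x\mapsto e_x$ and $b'_x\mapsto f_x$.

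The $E(L)$-conjugates of the $b_x$ span the $\QQ$-simple Lie algebra $\so(\widetilde L_\QQ)$ and have nilpotent images in $R$. By the Poincar\'e--Birkhoff--Witt theorem, $R_0$ is finite-dimensional. As $G$ is semisimple and simply connected, the homomorphism integrates to the desired $\pi$.
\end{proof}

\section{From Hilbert schemes to K3 surfaces}

\subsection{} Recall from \cite{KMP,HuyMot} that $\hh^2_\tr(S)=(S,p_\tr)$, where $p_\tr$ is the diagonal minus a sum of exterior products of cycles. Its only non-trivial Chow group is the group $A(S)\subset\CH^2(S)$ of zero-cycles of degree zero. We also view $A(S)$ as a subspace of the Grothendieck group $K(S)$. An equivalence $\Phi$ maps $A(S)$ to $A(S')$, and this map is the one induced by $t(\Phi)=p_\tr\circ v_2(\Phi)\circ p_\tr$.

Extending the ground field is injective on Chow groups with rational coefficients, so we may assume that $k$ has infinite transcendence degree over its prime field. The following is then well known, cf.\ \cite{KMP}.

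\begin{lem}\label{lem:faithful}
A morphism $f\colon\hh^2_\tr(S)\to\hh^2_\tr(S')$ that vanishes on $A(S)$ is zero.
\end{lem}

\begin{proof}
The correspondence $f=f\circ p_\tr$ annihilates all zero-cycles. By \cite{BS}, it is supported on $C\times S'$ for a curve $C\subset S$. Since ${\rm Pic}^0(S')=0$, it is then a sum of exterior products of cycles. Hence $f=p_\tr\circ f\circ p_\tr=0$.
\end{proof}

In particular, $t(\Phi'\circ\Phi)=t(\Phi')\circ t(\Phi)$. Call an autoequivalence \emph{symplectic} if it acts as the identity on $H^2_\tr(S)$. One implication in Theorem \ref{thm:main} follows by passing to cohomology. The other is obtained by applying the next statement to $\Phi_2^{-1}\circ\Phi_1$.

\begin{prop}\label{prop:symp}
If ${\rm char}(k)\neq2$, every symplectic autoequivalence $\Phi$ of $\Db(S)$ satisfies $t(\Phi)=\id$.
\end{prop}

\subsection{} We first assume $k=\CC$. Let $N\coloneqq\NS(S)$, choose $m$ as in Section \ref{sec:groups}, and put
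$$n\coloneqq m+1,\qquad X\coloneqq S^{[n]}.$$
Then $\NS(X)=N\oplus\ZZ\delta=L$, where $2\delta$ is the class of the exceptional divisor. Moreover, $\widetilde H(X)=\widetilde H(S,\QQ)\oplus\QQ\delta$, and $\widetilde N$ is the algebraic part of the Mukai lattice $\widetilde H(S,\ZZ)$.

The equivalence $\Db(X)\cong\Db_{\Sn_n}(S^n)$ of Bridgeland--King--Reid and Haiman \cite{BKR,Haiman} gives a homomorphism
$$\Aut(\Db(S))\longrightarrow\Aut(\Db(X)),\qquad\Phi\longmapsto\Phi^{[n]},$$
where $\Phi^{[n]}$ corresponds to $\Phi^{\boxtimes n}$ with its natural linearization \cite{Ploog}. It sends the tensor product with $x\in N$ to the tensor product with $x\in L$.

\begin{lem}\label{lem:embed}
There is an injective linear map $j\colon K(S)\to K(X)$ with $\Phi^{[n]}\circ j=j\circ\Phi$ for all $\Phi\in\Aut(\Db(S))$.
\end{lem}

\begin{proof}
The space $K(X)\cong K_{\Sn_n}(S^n)$ is a module over the ring of rational class functions on $\Sn_n$, and $\Phi^{[n]}$ is linear over this ring. Let $\chi$ be the characteristic function of the $n$-cycles and put $j(a)\coloneqq\chi\cdot a^{\boxtimes n}$. This map intertwines $\Phi$ and $\Phi^{[n]}$.

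The class $(a+b)^{\boxtimes n}-a^{\boxtimes n}-b^{\boxtimes n}$ is a sum of classes induced from the subgroups $\Sn_i\times\Sn_{n-i}$, $0<i<n$, on which $\chi$ vanishes. So $j$ is additive. Restricting $j(a)$ to the small diagonal and taking the trace of an $n$-cycle gives the Adams operation $\psi^n(a)$, as in \cite{Atiyah}. Since $\psi^n$ is bijective on $K(S)$, the map $j$ is injective.
\end{proof}

By Taelman \cite[Thm.\ A]{Taelman}, the cohomological action of any $\Psi\in\Aut(\Db(X))$ normalizes $\llv\cong\so(\widetilde H(X))$. As $\widetilde H(X)$ has odd dimension, it acts on $\llv$ by conjugation with a unique element $\widetilde\Psi\in{\rm O}(\widetilde H(X))/\pm1$. For the tensor product with $x\in L$ this element is $B_x$. By Beckmann \cite[Thm.\ 7.4]{Beckmann}, for $\Phi^{[n]}$ it is
$$B_{-\delta/2}\circ(\Phi^H\oplus\id_{\QQ\delta})\circ B_{\delta/2}.$$
So the homomorphism $\gamma(\Psi)\coloneqq B_{\delta/2}\circ\widetilde\Psi\circ B_{-\delta/2}$ satisfies
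\begin{equation}\label{eqn:gamma}
\gamma(\otimes\,x)=B_x\qquad\text{and}\qquad\gamma(\Phi^{[n]})=\Phi^H\oplus\id.
\end{equation}
Theorem \ref{thm:HK} now reads
\begin{equation}\label{eqn:kernel}
\gamma(\Psi)=1\ \Longrightarrow\ v(\Psi)=\pm[\Delta_X].
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:symp} in characteristic zero]
The surface and the kernel are defined over a finitely generated field, so we may assume $k=\CC$.

Let $R\coloneqq\CH^*(X\times X)$, with composition of correspondences as product. It acts on $\CH^*(X)$, which we identify with $K(X)$ by the Mukai vector. Let $T$ be the spherical twist in $\ko_S$, which acts on the Mukai lattice by $\tau$. For $x\in L_\QQ$ define
$$e_x\coloneqq\Delta_*(x)\qquad\text{and}\qquad f_x\coloneqq v(T^{[n]})\circ e_x\circ v(T^{[n]})^{-1}.$$
For $x\in L$, the elements $\exp(e_x)$ and $\exp(f_x)$ are the Mukai vectors of autoequivalences which $\gamma$ sends to $B_x$ and $B'_x$, by (\ref{eqn:gamma}). So (\ref{eqn:kernel}) verifies the assumption of Proposition \ref{prop:rigid}, and we obtain an algebraic representation $\pi$ of $G=\Spin(\widetilde L_\QQ)$ with values in $R$.

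Line bundles on $S$ and the twist $T$ act trivially on $A(S)$. By Lemma \ref{lem:embed}, the operators $e_x$ and $f_x$ with $x\in N$ therefore annihilate $j(A(S))$. They generate the image of $\so(\widetilde N_\QQ)$. Hence the connected subgroup $\Spin(\widetilde N_\QQ)\subset G$ acts trivially on $j(A(S))$.

Let now $\Phi$ be symplectic and let $g$ be its action on $\widetilde N$. As $\widetilde H(S,\ZZ)$ is unimodular and $\Phi^H$ is the identity on $T(S)=\widetilde N^\perp$, the isometry $g$ acts trivially on the discriminant group of $\widetilde N$. By \cite{HMS}, it preserves the orientation of positive planes. Replacing $\Phi$ by $T\circ\Phi$ if necessary, which changes neither these properties nor the action on $A(S)$, we may assume $\det(g)=1$.

By Proposition \ref{prop:gen}, a lift $\tilde g\in\Spin(\widetilde N_\QQ)(\QQ)$ is a word in the $B_x$ and $B'_x$ with $x\in L$. The corresponding autoequivalence $\Psi$ of $\Db(X)$ satisfies $v(\Psi)=\pi(\tilde g)$ and $\gamma(\Psi)=\gamma(\Phi^{[n]})$. A second application of (\ref{eqn:kernel}) gives
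$$v(\Phi^{[n]})=\pm\pi(\tilde g).$$
So $\Phi^{[n]}$ acts on $j(A(S))$ by a sign, and hence $\Phi$ acts on $A(S)$ by the same sign. By Lemma \ref{lem:faithful}, $t(\Phi)=\pm\id$. The action on $T(S)\neq0$ shows that the sign is $+$.
\end{proof}

\subsection{} It remains to treat positive characteristic, which is done by lifting the pair $(S,\Phi)$.

\begin{proof}[Proof of Proposition \ref{prop:symp} in characteristic $p>2$]
If $S$ is supersingular, then $\rho(S)=22$ by the Tate conjecture \cite{MP}, and $A(S)=0$ by \cite{Fakh}. So $\hh^2_\tr(S)=0$ by Lemma \ref{lem:faithful}.

If $S$ has finite height, it admits a projective lift $\ks$ over the ring $W$ of Witt vectors to which all line bundles extend \cite[Cor.\ 4.2]{LM}. We deform the kernel $E$ of $\Phi$ as in \cite[Sec.\ 6]{LO}. The kernel identifies $S$ with an open subspace of the moduli space of simple complexes on $S$ without self-extensions of negative degree. For each $E_x=\Phi(k(x))$, the trace $\Ext^2(E_x,E_x)\to H^2(S,\ko_S)$ is bijective. So the only obstructions to deforming $E_x$ are those to deforming its determinant, and these vanish on $\ks$. The relative moduli space over $W$ is therefore smooth along $S$ and defines a second formal lift $\ks'$ of $S$.

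All classes in $\widetilde N$ extend to perfect complexes on $\ks$, so we can form their determinants of cohomology against the universal twisted complex. A class with Euler pairing one against $E_x$ trivializes the gerbe. The classes orthogonal to $E_x$ then provide lifts of all line bundles on $S$ to $\ks'$. Thus $\ks'$ is projective, and $E$ lifts to the kernel of an equivalence $\Db(\ks')\congpf\Db(\ks)$.

Identify the de Rham cohomology of both lifts with $H^2_{\rm cris}(S/W)$. After inverting $p$, the two lines $F^2H^2_{\rm dR}(\ks'/W)$ and $F^2H^2_{\rm dR}(\ks/W)$ are contained in $H^2_\tr(S)$, and the lifted kernel maps the first to the second. It acts on $H^2_\tr(S)$ as $\Phi$ does, that is, as the identity. So the two lines agree. For $p>2$, a lift of a K3 surface to $W$ is determined by this line; this is the crystalline local Torelli theorem, see \cite[Sec.\ 2]{Ogus} and \cite[Sec.\ 3]{BO}. Hence $\ks'\cong\ks$ as lifts of $S$, and $\Phi$ lifts to a symplectic autoequivalence of the geometric generic fibre.

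There the identity $p_\tr\circ v_2\circ p_\tr=p_\tr$ has already been proved. Since the two fibres have the same N\'eron--Severi group, it specializes to $t(\Phi)=\id$. This also completes the proof of Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
For $N=\ZZ h$ with $q(h)=d$, the group $E(N)$ is generated by two unipotent matrices in $\Gamma_0(d)$, and it has infinite index once $d>4$. Proposition \ref{prop:gen} nevertheless writes every element of $\Gamma_0(d)$ as a product of unipotent matrices, now with entries in $\QQ(\sqrt{md})$. The individual factors act on $\Db(S^{[m+1]})$, but in general not on $\Db(S)$.
\end{remark}

\section{Consequences and open questions}

We deduce the remaining statement of the introduction and indicate the limits of the method.

\subsection{} Let $\varphi$ be an admissible isometry between complex projective K3 surfaces. Its restriction to $T(S)$ extends to a Hodge isometry of Mukai lattices. After composing with $-\id$ on $H^0\oplus H^4$ if necessary, the extension preserves orientations and is induced by an equivalence $\Phi$, cf.\ \cite[Ch.\ 16]{HuyK3}.

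Let $c$ and $c'$ be the Beauville--Voisin classes of $S$ and $S'$, and use them to define the transcendental motives. For an orthogonal basis $\{\ell_i\}$ of $\NS(S)_\QQ$, put
$$\hh(\varphi)\coloneqq c\times S'+S\times c'+\sum\frac{\ell_i\times\varphi(\ell_i)}{(\ell_i,\ell_i)}+t(\Phi).$$
By Theorem \ref{thm:main}, this does not depend on $\Phi$. Compatibility with composition then follows from that of $t$.

The inverse of $\Phi_E$ has kernel $E^\vee[2]$, and $v_2(E^\vee[2])=v_2(E)$. So the inverse of $\hh(\varphi)$ is its transpose. Moreover, $\hh(\varphi)$ sends $c$ to $c'$. Fu and Vial \cite{FV} show that a correspondence with these two properties is an isomorphism of Frobenius algebra objects. This proves Corollary \ref{cor:functor}.\qed

\subsection{} The integral Chow group of zero-cycles on a complex K3 surface is torsion free, and the group of Hodge isometries of $T(S)$ is finite cyclic, cf.\ \cite[Ch.\ 3 and 12]{HuyK3}. So Theorem \ref{thm:main} and Lemma \ref{lem:faithful} describe the action of autoequivalences on zero-cycles completely.

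\begin{cor}
For a complex projective K3 surface $S$, the representations of $\Aut(\Db(S))$ on $T(S)$ and on the group of zero-cycles of degree zero modulo rational equivalence have the same kernel. The image of either is the finite cyclic group of Hodge isometries of $T(S)$. Symplectic autoequivalences act as $\id$ and anti-symplectic ones as $-\id$.\qed
\end{cor}

For the last assertion, compose with the shift. Applied to automorphisms, the corollary gives a uniform proof of Bloch's conjecture for (anti-)symplectic automorphisms of K3 surfaces, established case by case in \cite{Voisin,HuyAut,LYZ,CL}.

\subsection{} Since morphisms of Chow motives inject into those over the algebraic closure, Theorem \ref{thm:main} holds over any field of characteristic $\neq2$, with the transcendental motive defined by the geometric N\'eron--Severi group. Characteristic two is excluded because of the lifting argument.

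\subsection{} Fu and Vial \cite[Sec.\ 5]{FV} ask more generally whether the cycle attached to a chain of \emph{twisted} derived equivalences depends only on the induced rational Hodge isometry. Theorem \ref{thm:main} answers this when all Brauer classes are trivial. We do not settle the general case. The proof of Proposition \ref{prop:gen} uses the hyperbolic plane in $\widetilde N$, which a twisted K3 surface need not have. Moreover, a chain in which the Brauer class changes does not compose to a single equivalence, so Theorem \ref{thm:HK} has nothing to apply to.

\end{document}
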